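# Intermingled Bernoulli components: local ergodicity fails for nonuniformly hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed connected manifold of dimension at least three we construct a $C^\infty$ volume-preserving diffeomorphism with nonzero Lyapunov exponents almost everywhere and any prescribed finite number $k\ge2$ of ergodic components. Each component is Bernoulli and meets every open set in positive volume. Thus hyperbolic ergodic components need not be open mod 0, and hyperbolic absolutely continuous measures can have intermingled basins. The dimension bound is sharp.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $d$, and let $m$ be a probability measure with smooth positive density. Pesin [P] proved that a smooth $m$-preserving diffeomorphism with nonzero Lyapunov exponents almost everywhere has at most countably many ergodic components. The *local ergodicity problem* asks whether these components must be open mod 0; see [BP]. If they were, topological transitivity would imply ergodicity. Fayad [Fa] calls the construction of non-open hyperbolic components "a challenging problem". Fakhari and Homburg [FH] ask for two hyperbolic ergodic absolutely continuous invariant measures whose basins are intermingled.

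The best previous results are as follows.

* Local ergodicity holds under additional hypotheses: a continuous stable foliation [P], suitable invariant cone fields [KB], or partial hyperbolicity with all central exponents of one sign [BDP].
* A transitive surface diffeomorphism has at most one hyperbolic SRB measure [RRTU1]. So on surfaces, transitivity and nonzero exponents do imply ergodicity of volume.
* Every closed connected manifold of dimension at least two carries a hyperbolic Bernoulli diffeomorphism [Ka, DP]. There are hyperbolic examples with many components [DHP, CHY], all open mod 0.
* An open dense hyperbolic component can coexist with a set of positive volume having zero exponents [Fa, HPT].
* Intermingled basins are known for singular hyperbolic measures [Kan, BoP], for absolutely continuous measures with zero exponents [W], and for thick attractors of symbolic skew products [FH].

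**Theorem A.** *Let $d\ge3$ and $k\ge2$. There are a $C^\infty$ diffeomorphism $F$ of $M$ preserving $m$ and a partition mod 0 of $M$ into invariant sets $E_1,\dots,E_k$ of measure $1/k$ such that:*

1. *all Lyapunov exponents of $F$ are nonzero almost everywhere;*
2. *each $F|E_j$ is Bernoulli;*
3. *$m(E_j\cap O)>0$ for every $j$ and every nonempty open $O\subset M$.*

So $F$ is topologically mixing and not ergodic, and no component contains an open set mod 0. By [RRTU1] the theorem is false for $d=2$. The product of $F$ with a sufficiently strong Anosov automorphism of $\mathbb T^2$ is a partially hyperbolic example, so the sign hypothesis in [BDP] cannot be dropped.

The measures $k\,m|_{E_j}$ are hyperbolic, ergodic and absolutely continuous, and their basins are intermingled everywhere. This answers the question of [FH], with the $E_j$ as ergodic attractors in the sense of [PS]. The supports of the measures coincide, as they must in any volume-preserving example. We do not treat the dissipative variant that requires distinct supports.

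**Theorem B.** *Let $d\ge3$ and $k\ge2$. There is a $C^\infty$ flow on $M$ preserving $m$, with nonzero exponents transverse to the flow almost everywhere and exactly $k$ ergodic components, each of full support.*

**Method.** We build a flow in a network of pipes and modify its time-one map to a hyperbolic Bernoulli map $f$. The map $F$ is a lift of $f$ to a $k$-fold cover of the network. We make the cocycle of the cover the coboundary of a measurable function that takes every value mod $k$ in every open set. This function is a sum of indicator functions of long thin tubes. The main difficulty is that removing the zero exponent folds the tubes. They must be unfolded exactly, by $C^\infty$-small modifications (Lemma 7).

The use of wild coboundaries comes from Furstenberg [Fu] and Veech [V]. Transplanting a system to any manifold by making it flat at the boundary is Katok's idea [Ka]. The mechanism that removes the zero exponent is due to Shub and Wilkinson [SW]. Our "kicks" are related to the plugins of [BGH].

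We use three known results. In the first two, $g$ is a smooth $m$-preserving diffeomorphism of $M$.

**(T1)** [P] The set where all exponents of $g$ are nonzero is, mod 0, a countable union of ergodic components of positive measure. If this set has full measure and all powers of $g$ are ergodic, then $g$ is Bernoulli.

**(T2)** [P, PS; see RRTU2] Almost every point has local stable and unstable manifolds, tangent to the sums of the Oseledets spaces with negative and positive exponents. If $E$ is invariant mod 0, then for almost every $x\in E$, almost every point of each of these manifolds lies in $E$. Zero exponents are allowed.

**(T3)** Two volume forms of equal finite mass on a connected oriented open manifold are diffeomorphic [GS]. An open subset of $\mathbb R^d$ has a volume-preserving embedding into any connected $d$-manifold with a volume form of at least the same mass [S].

## 2. A flow in a network

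### Symbols

Put $\mathbb I=(0,1)$ and $\square=\mathbb I\times\mathbb I^{d-2}$, with points $y=(u,v)$. The alphabet is $\mathcal A=\{1,2,\dots\}^{d-2}$, and $|a|=\max a_i$. Enumerate $\mathcal A$, beginning with $(1,\dots,1)$ and $o=(2,\dots,2)$. A symbol $(n,\dots,n)$ with $n\ge4$ is called *spare*.

Let $(q_n)$ be a positive probability vector, to be chosen. Cut $\mathbb I$ into consecutive open intervals $J_n$ of length $q_n$. Put $V_a=\prod_iJ_{a_i}$ and $p_a=\prod_i q_{a_i}$. Also cut $\mathbb I$ into consecutive open intervals $U_a$ of length $p_a$. Let
$$\alpha_a:\mathbb I\to U_a,\qquad \beta_a:\mathbb I^{d-2}\to V_a$$
be the increasing coordinatewise affine bijections. On tuples, $\alpha_a$ acts only on $u$ and $\beta_a$ only on $v$. For spare $e$, their fixed points are $u_e\in U_e$ and $v_e\in V_e$.

### The network

A *junction* is a copy of $\mathbb I^{d-1}\times\mathbb I$ with coordinates $(x,z)$. We call $x_1$ the $u$-direction and the other $x_i$ the $v$-directions. On the entrance face $z=0$ and on the exit face $z=1$, choose for each $i$ a finite or infinite left-to-right sequence of open intervals with disjoint closures in $\mathbb I$. Their products are the *ports*.

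A *pipe* is a copy of $\mathbb I^{d-1}\times[0,1]$, glued from an exit port to an entrance port by increasing coordinatewise affine maps. Junctions and pipes are called *cells*.

A *gate* is the following finite assembly. It begins with a junction having one entrance port and three exit intervals in each $v$-direction. It ends with the mirror image of that junction. Corresponding ports are joined by pipes, except for the central pair. Between the central ports we put, in order:

* a pipe;
* a junction with three exit intervals in the $u$-direction;
* three parallel pipes, the middle one being the *core* of the gate;
* the mirror junction and a pipe.

The *main junction* has exit intervals indexed by $\mathcal A$ in the $u$-direction, and entrance intervals indexed by $1,2,\dots$ in each $v$-direction. Every sequence not mentioned consists of one interval. Thus the ports of both faces are indexed by $\mathcal A$. Join exit $a$ to entrance $a$ by *line $a$*, which consists of a *working pipe*, a gate $a^-$, a pipe, a gate $a^+$, and a pipe.

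The result is a connected oriented open manifold $W$. Fix a volume form $\omega$ of mass one whose density in each cell extends smoothly and positively to the closed cube. For example, take it constant in each junction and a function of $z$ in each pipe.

Define a connected $\mathbb Z_k$-cover $\widetilde W\to W$ by taking $k$ copies of each junction. The core of gate $a^\pm$ joins copy $j$ to copy $j\pm1$. All other pipes preserve $j$. Give $\widetilde W$ the lifted volume divided by $k$.

**Lemma 1.** *Each of $W$ and $\widetilde W$ has a volume-preserving embedding onto an open subset of full measure in $M$.*

*Proof.* Place the closed junction cubes disjointly and locally finitely in $\mathbb R^d$, preserving orientation. Attach the pipes one at a time as one-handles that are thin away from their ports. This is possible because the gluings respect orientation and, for $d\ge3$, the complement of the cubes and finitely many such handles is connected.

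So our manifold is diffeomorphic to an open subset of $\mathbb R^d$, which we may take bounded and of volume one. By the first part of (T3), we may assume that its volume form is Lebesgue measure. Now embed it, by the second part, in the complement of a cut locus in $M$. That complement is an open ball of full measure. ∎

Fix these two embeddings. A compactly supported vector field on $W$ and its lift give two vector fields on $M$. Let $\mathcal X$ be the completion of the compactly supported fields in the $C^r(M)$ norms of both, for all $r$. An element of $\mathcal X$ and its lift extend by zero to $C^\infty$ fields on $M$. A *small* modification will always mean one that is $C^\infty$-small on $M$ under both embeddings.

### The flow

Assign to each gate $a^\pm$ a *window* $R_a^\pm$. A window is an open coordinate box $I\times V$ with closure in $\square$. Its *walls* are $\partial I\times V$ and the hyperplanes $v_i=\mathrm{const}$ through the faces of $V$. The *default* window is $U_o\times V_o$.

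Give each interval $I$ defining ports a weight $\mathrm w(I)$. In the main junction the exit weights are $p_a$ and the entrance weights are $q_n$. In a gate, the weights of a triple are the lengths of the three intervals into which the corresponding side of the window cuts $\mathbb I$. A single interval has weight one.

Give the main junction flux $\kappa\in(0,1]$. The flux of a pipe is the flux of either adjacent junction times the product of the weights of the port. This determines the flux $\Phi$ of every cell. The working pipe of line $a$ has flux $\kappa p_a$.

For $j\ge1$ choose a smooth nondecreasing function $\theta_j$ rising from 0 to 1, with $\theta_j'$ compactly supported in $\mathbb I$ and positive on $[\frac1{3j},1-\frac1{3j}]$. Let $\theta_j^I$ be its rescaling to an interval $I$. Choose smooth $s_j:[0,1]\to[0,1]$ equal to 1 near 0 and to 0 on $[\frac1{3j},1]$. For an entrance interval $I$ and an exit interval $I'$ in the same direction, put
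$$\zeta_{j,I,I'}(x,z)=s_j(z)\theta^I_j(x)+s_j(1-z)\theta_j^{I'}(x)+\bigl(1-s_j(z)-s_j(1-z)\bigr)\theta_j(x).$$
Let $(\delta_j)$ be another positive probability vector. In junctions and pipes respectively, set
$$\xi_i=\sum_{j,I,I'}\delta_j\mathrm w(I)\mathrm w(I')\,\zeta_{j,I,I'}(x_i,z),\qquad \xi_i=\sum_j\delta_j\theta_j(x_i).$$
Then $\partial_{x_i}\xi_i>0$ in every cell. Define $X$ by
$$i_X\omega=\Phi\,d\xi_1\wedge\dots\wedge d\xi_{d-1},$$
with the orientation for which $z$ increases. Smoothness is proved in Lemma 2. Write $\phi^t$ for the flow.

In a cell, the flow lines are the level sets of $\xi$, and $\xi$ maps each interior slice $z=\mathrm{const}$ diffeomorphically onto $\square$. The weights on a face of a junction cut $\square$ into open boxes, one for each port. The flow line $\xi=y$ reaches a port exactly when $y$ lies in its box. There the junction's $\xi$ is the affine image of the pipe's $\xi$.

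Let $\Sigma(y)$ and $\Sigma_a(y)$ be the points with $z=1/2$ and $\xi=y$ in the main junction and in the working pipe of line $a$. We obtain this description:

* The flow takes $\Sigma(\alpha_ay)$ to $\Sigma_a(y)$ in a time $\sigma_a(y)$, which is smooth on $\square$.
* If $y$ is on no wall of $R_a^\pm$, the flow takes $\Sigma_a(y)$ to $\Sigma(\beta_ay)$ in a smooth time $\tau_a(y)$. It passes through the core of gate $a^\pm$ exactly when $y\in R_a^\pm$.
* If $y$ is on a wall, the forward orbit of $\Sigma_a(y)$ never leaves line $a$.

In the working pipe, $X/(\kappa p_a)$ is bounded and independent of $q$ and $\kappa$. Flow $\Sigma_a(y)$ along this field for time $l_as$, with $l_a>0$ small and independent of $q,\kappa$. This gives coordinates $(y,s)\in\square\times(-3,3)$ on the *box* of line $a$. There
$$X=\varepsilon_a\partial_s,\qquad \varepsilon_a=\kappa p_a/l_a,\qquad \omega=l_a\,dy\,ds.$$

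Write $\mathcal L(g)=\int_\square\log(1+|g|)\,dy$. This functional is subadditive.

**Lemma 2.** *Given $N\ge3$, one can choose $\delta,q,\kappa$ with $q_n\le q_1=q_2=1/N$ and $\lambda_0:=-\sum q_n\log q_n<\infty$ so that the following hold.*

*(a) For all windows, $X$ is divergence free and belongs to $\mathcal X$. Changing the windows of line $a$ changes $X$ by a field that tends to 0 in $\mathcal X$ as $|a|\to\infty$, uniformly in the windows.*

*(b) We have $\varepsilon_a\to0$. For each compactly supported field $Y$ on $\square\times(-3,3)$, the field $\varepsilon_aY$, placed in the box of line $a$, tends to 0 in $\mathcal X$.*

*(c) With default windows, $\sum_ap_a\bigl(\mathcal L(\partial_u\sigma_a)+\mathcal L(\partial_u\tau_a)\bigr)<\infty$.*

*(d) All $\varepsilon_a\le1/100$, and $\phi^t\Sigma(y)$ stays in the main junction for $|t|\le2$. With default windows, $(\sigma_e+\tau_e)(u_e,v_e)$ is irrational for every spare $e$.*

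*Proof.* (a) Consider a closed route through two lines $a,b$, possibly equal, with a choice of path through each gate. Fix indices $j_1,\dots,j_{d-1}$. On each pipe of the route put the form $\bigwedge_i d\theta_{j_i}(x_i)$. On each junction crossing put $\bigwedge_i d\zeta_{j_i,I_i,I_i'}$, where $\prod I_i$ and $\prod I_i'$ are the ports used. These add up to a smooth, closed, compactly supported form on $W$ that does not depend on any weight.

By multilinearity, $i_X\omega$ is the sum of these forms with coefficients
$$\tfrac12\kappa\,\delta_{j_1}\cdots\delta_{j_{d-1}}\,p_ap_b\,\mathrm w,$$
where $\mathrm w\le1$ is the product of the weights of the choices made in the gates. Only finitely many terms have $\max(j_i,|a|,|b|)=n$, and their coefficients are at most $\max(\delta_n,q_n)$. If $\delta_n$ and $q_n$ decay fast enough, the series therefore converges absolutely in $\mathcal X$, uniformly in the windows. This proves (a). In the same way the $\xi_i$ are smooth on the closed cubes. Fix such a $\delta$.

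(b) The box coordinates do not depend on $q$. Take $q_n$ small compared with $l_a$ and with the derivatives up to order $n+1$ of both box charts and their inverses, for $|a|=n$, on the $n$-th set of a compact exhaustion.

(c) Let $\sigma(y)$ be the time to cross a cell, or half a cell, from $P(y)$ to $P'(y)$. Put $\mathcal J=\prod\partial_{x_i}\xi_i$. The speed $\dot z$ is comparable to $\mathcal J$, and $|\partial_uP|\le C/\mathcal J(P)$. Differentiate $\phi^{\sigma}P=P'$, take the $z$-component and apply Gronwall's inequality in the closed cube. This gives
$$|\partial_u\sigma|\le \frac{Ce^{C\sigma}}{\mathcal J(P)\mathcal J(P')}.$$
The function $\sigma$ is integrable because the cell has finite volume. Also $dy=\mathcal J\,dx$ on each slice, and $\mathcal J|\log\mathcal J|$ is bounded. Hence $\mathcal L(\partial_u\sigma)<\infty$.

So the main junction contributes a finite amount to the sum in (c). Times spent inside line $a$ equal $(\kappa p_a)^{-1}$ times functions depending only on $\omega,\delta,N$. They contribute at most $p_a\bigl(C_a+2\log\frac1{\kappa p_a}\bigr)$, which is summable if $q_n$ decays fast enough.

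All the decay conditions are upper bounds on $q_n$ for large $n$, so they are compatible with the other requirements on $q$.

(d) Take $\kappa$ small and outside a countable set. ∎

With default windows, $\tau_a$ is smooth wherever all $v_i>2/N$. This region contains $\overline{V_b}$ for every spare $b$. We use this fact repeatedly.

## 3. Modifications and the return map

Define *twists* and *shears* by
$$T_\rho(y,t)=(y,t+\rho(y)),\qquad S_c(u,v,t)=(u+c\sin2\pi t,\,v,\,t).$$
Besides changing windows, we use two modifications in the box of a line.

**Delays.** Let $\Theta(u,v,s)=(\Xi(u,v,s),v,s)$ be a compactly supported diffeomorphism of $\square\times(-3,-1)$ or of $\square\times(1,3)$. Replace $i_X\omega$ by its push-forward under $\Theta$. If $\xi$ denotes the first coordinate of $\Theta^{-1}$, the new field is
$$\varepsilon_a(\partial_u\xi\,\partial_s-\partial_s\xi\,\partial_u).\tag{1}$$
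It is divergence free. Its flow lines are $s\mapsto\Theta(y,s)$, with $\dot s=\varepsilon_a/\partial_u\Xi$. The only effect on the description in Section 2 is to add
$$\varepsilon_a^{-1}\int(\partial_u\Xi-1)\,ds\tag{2}$$
to $\sigma_a$ or to $\tau_a$, respectively.

**Kicks.** On $|s|<1$ use the coordinate $t=s/\varepsilon_a$, so that $\phi^1$ is the unit translation $g$. Let $K\in C_c^\infty(\square)$ satisfy $\varepsilon_a|\partial_uK|\le1/100$, and let $|c|<\operatorname{dist}(\operatorname{supp}K,\partial\square)$. Fix a cutoff $\chi$ equal to 1 for $s\le-1/4$ and to 0 for $s\ge1/4$.

Let $H_c$ be the time-one map, in each $(u,t)$-plane, of the Hamiltonian
$$\mathcal H=\chi(\varepsilon_at)\,K(u-c\sin2\pi t,v),\qquad \dot t=\partial_u\mathcal H,\quad \dot u=-\partial_t\mathcal H.$$
The map $H=H_cH_0^{-1}$ moves $s$ by at most $1/50$. It is the identity for $s\ge1/3$. For $s\le-1/3$ it equals
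$$h_a=S_cT_{\partial_uK}S_{-c}T_{\partial_uK}^{-1},\tag{3}$$
which commutes with $g$. Hence $\psi_a=g^{-1}HgH^{-1}$ is volume preserving and compactly supported in $|s|\le1/2$. The kick replaces $g$ by $g\psi_a=HgH^{-1}$. For fixed $a$ and $K$, it is small when $c$ is small. In a line without a kick, $h_a$ and $\psi_a$ are the identity.

A *system* is a choice of windows, delays and kicks. If infinitely many lines are modified, we require the modifications to converge in $C^\infty$ under both embeddings. Put
$$f=\phi^1\circ\prod_a\psi_a,$$
and define $F$ by lifting each factor to $\widetilde W$. Through Lemma 1, both are $C^\infty$ volume-preserving diffeomorphisms of $M$.

### The return map

Let $\Omega=\square\times\mathbb R$ and $\bar\Omega=\square\times\mathbb R/\mathbb Z$. Define $\pi:\Omega\to W$ by
$$\pi(y,t+n)=f^n\phi^t\Sigma(y)\qquad(0\le t<1,\ n\in\mathbb Z).$$
It is a local diffeomorphism, and $\pi^*\omega=\kappa\,dy\,dt$. Identify $\bar\Omega$ with $D=\pi(\square\times[0,1))$. Almost every orbit meets $D$, because the orbits trapped in a line or junction form a null set.

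Follow an orbit backwards through line $a$. The kick changes its coordinates by $h_a$, so $\pi\circ Q_a=\pi$, where
$$Q_a=\alpha_a\,T_{\sigma_a}\,h_a\,T_{\tau_a}\,\beta_a^{-1}.\tag{4}$$
This map is defined at $(\beta_ay,t)$ whenever $y$ is on no wall of $R_a^\pm$.

Together the $Q_a$ form an injective volume-preserving local diffeomorphism $Q$, defined on an open set of full measure in $\Omega$. It commutes with unit translation in $t$, and it maps *fibres* $\{v=\mathrm{const}\}$ into fibres. On $\bar\Omega$ it is the first return map of $f^{-1}$ to $D$. The first return map of $F^{-1}$ to $D\times\mathbb Z_k$ is
$$(x,j)\mapsto(Qx,\,j-\gamma(x)),\qquad \gamma(\beta_ay,t)=1_{R_a^+}(y)-1_{R_a^-}(y).\tag{5}$$

For a word $w=a_1\dots a_n$ put
$$Q_w=Q_{a_n}\cdots Q_{a_1},\quad \alpha_w=\alpha_{a_n}\cdots\alpha_{a_1},\quad\beta_w=\beta_{a_1}\cdots\beta_{a_n},\quad V_w=\beta_w(\mathbb I^{d-2}).$$
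Let $\mathcal V$ be the full-measure set of $v$ that lie in some $V_w$ of every length. Let $\Lambda=\bigcap_n\operatorname{Im}Q^n$. Then $x\in\Lambda$ exactly when the forward $f$-orbit of $\pi(x)$ visits $D$ infinitely often. We shall maintain the following Markov property.

**(M)** *$Q$ is defined at every point of $\Lambda$ with $v\in\mathcal V$.*

It follows that all iterates of $Q$ are defined, and smooth, near such a point. Default windows never violate (M). Their hyperplane walls give $v\notin\mathcal V$, and a point with $u\in\partial U_o$ is not in the image of $Q$.

## 4. A criterion for the Bernoulli property

In this section the system satisfies (M), and a fixed spare line $e$ is unmodified. Put $r=\sigma_e+\tau_e$ and $L(v)=\{(u_e,v)\}\times\mathbb R$.

**Lemma 3.** *For $v\in\mathcal V$, all iterates of $Q$ are defined on $L(v)$. The union over all words of the curves $\Gamma_w(v)=Q_wL(\beta_wv)$ is dense in the fibre over $v$.*

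*Proof.* The map $Q_e$ takes $L(\beta_ev)$ onto $L(v)$. Iterating gives $L(v)\subset\Lambda$, and (M) applies.

Modulo unit translation, $\Gamma_w(v)$ is an essential simple closed curve in the annulus $\mathbb I\times\mathbb R/\mathbb Z$. The area on its left is $\oint u\,dt$. Twists and shears preserve this integral, so it equals $\alpha_w(u_e)$.

Curves given by words of the same length $n$ are disjoint, since $Q^n$ is injective. If an open disc avoids them all, their areas omit a subinterval of $\mathbb I$ whose length is the area of the disc. This is impossible for large $n$: the intervals $\alpha_w(\mathbb I)$ have length at most $2^{-n}$ and cover almost all of $\mathbb I$. ∎

Let $\lambda_1\ge\lambda_2$ be the Lyapunov exponents of the return map $Q$ along the fibres. Let $\lambda_{\max}$ be the top exponent of $f$.

**Lemma 4.** *The $d-2$ exponents of $f$ on the quotient by the fibre directions are negative almost everywhere. Where $\lambda_1<0$, its two fibre exponents are positive. Moreover,*
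$$\int_M\lambda_{\max}\,dm=\kappa\Bigl((d-2)\lambda_0+\int_{\bar\Omega}\lambda_1\Bigr).$$

*Proof.* Let $\bar n\in[1,\infty)$ be the Birkhoff average of the return time. The exponents of $f$ are those of $Q$ multiplied by $-1/\bar n$. The exponents of $Q$ can be computed in the coordinates $(y,t)$, along returns to a compact set on which the coordinate and Riemannian norms are comparable.

The map $Q$ acts on $v$ by $\beta_a^{-1}$, and the successive symbols are independent with law $p$. So all quotient exponents of $Q$ equal $\lambda_0$. The fibre Jacobian is $p_a$, so $\lambda_1+\lambda_2=-(d-2)\lambda_0$. Therefore $\lambda_{\max}=-\lambda_2/\bar n$. Kac's formula now gives $\int\lambda_{\max}\,dm=-\kappa\int\lambda_2$. ∎

**Proposition 5.** *Suppose that*
$$\int_M\lambda_{\max}\,dm<\kappa(d-2)\lambda_0.\tag{6}$$
*Then $f$ is Bernoulli and has nonzero exponents almost everywhere.*

*Proof.* By Lemma 4, $\lambda_1<0$ on a set of positive measure, and $f$ is hyperbolic there. Fix $\ell\ge1$. By (T1), $f^\ell$ has an ergodic component $E$ of positive measure in that set. By (T1) again, it suffices to prove $m(E)=1$.

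Let $G\subset\Omega$ consist of the $x$ for which the backward $f^\ell$-orbit of $\pi(x)$ is equidistributed for normalized volume on $E$. Then $G=\pi^{-1}E$ mod 0. Let $G^\circ$ be the union of the interiors of $G$ in the fibres. Membership in either set is unchanged by $Q$ and by $t\mapsto t+\ell$.

*Step 1: almost every point of $G$ lies in $G^\circ$.* The unstable Oseledets space is the fibre direction at almost every point of $G$. By (T2), a typical local unstable manifold is therefore tangent to the fibres at almost all of its points, hence at all of them. It is two-dimensional, so it is an open piece of a fibre. Its points have the same backward averages, so it lies in $G$.

Suppose now that $m(E)<1$.

*Step 2: there is a graph near $v_e$ lying almost everywhere outside $G$.* Take a typical point outside $G$, and lift its local stable manifold to $\Omega$. By (T2), almost every point of this manifold is outside $G$. The manifold lies in $\Lambda$, because the typical orbit visits a compact subset of the interior of $D$ infinitely often.

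The quotient exponents are negative, so the stable space projects onto the $v$-space. By Fubini's theorem, the manifold contains a $C^1$ graph over an open set of $v$, almost all of whose points are outside $G$.

This open set contains a point $\beta_wv_e$. By (M), $Q_w$ is defined near the point of the graph over it. Applying $Q_w$ gives a graph $v\mapsto(u(v),v,t(v))$ over a neighbourhood of $v_e$, lying almost everywhere outside $G$.

*Step 3: $L(v)$ misses $G^\circ$ for almost every $v$.* Let $v\in V_e$ and $v_n=\beta_e^nv$. For large $n$, the map $Q_e^n$ sends the point of the graph over $v_n$ to $(\alpha_e^nu(v_n),v,t_n)$, where
$$t_n=t(v_n)+\sum_{i=0}^{n-1}r\bigl(\alpha_e^iu(v_n),\,\beta_e^{n-1-i}v\bigr).$$
For almost every $v$, all these points are outside $G$.

The arguments of $r$ stay in a compact subset of $\mathbb I\times V_e$, where $r$ is smooth. So the $i$-th term differs from $r_*=r(u_e,v_e)$ by $O(2^{-i}+2^{-(n-i)})$. Split the sum at $n/2$ and index the second half by $n-i$. Dominated convergence then shows that $t_n-nr_*$ converges.

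Since $r_*$ is irrational, our points accumulate, mod $\ell$, on all of $L(v)$. Thus $L(v)\cap G^\circ=\emptyset$ for almost every $v\in V_e$. Applying $Q_e$ gives this for almost every $v\in\mathbb I^{d-2}$.

Consequently, for almost every $v$, all the curves $\Gamma_w(v)$ miss $G^\circ$. By Lemma 3, $G^\circ$ misses almost every fibre. This contradicts Step 1. ∎

## 5. Removing the zero exponent

**Proposition 6.** *For a suitable $N$, there is a system satisfying (6) that has default windows and only finitely many modified lines.*

*Proof.* Fix $K\in C_c^\infty(\square)$ with $K\not\equiv0$ and $|\partial_uK|\le1$. Let $h$ be given by (3) with $c\ne0$ small. The $t$-derivative of the last component of $h$ is
$$\Delta=1-2\pi c\,\partial_u^2K(u-c\sin2\pi t',v)\cos2\pi t',\qquad t'=t-\partial_uK(u,v).$$
It is positive and nonconstant, and has mean one on $\bar\Omega$. By Jensen's inequality, $\int\log\Delta<0$.

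On fibre vectors use the norm $\max(\sqrt N|\dot u|,|\dot t|)$. Since $p_a\le1/N$, the fibre derivative of $\alpha_ah$ has norm at most $\Delta+C/\sqrt N$, with $C$ depending only on $h$. Choose $N$ so that
$$\int\log(\Delta+C/\sqrt N)=-3\epsilon<0,$$
and apply Lemma 2.

The fibre derivative of $T_\rho$ has norm at most $1+|\partial_u\rho|$. Also $\alpha_aT_{\sigma_a}=T_{\sigma_a\circ\alpha_a^{-1}}\alpha_a$, and $h$ and the twists preserve volume. Consider the integral over $\bar\Omega$ of the logarithm of the norm of the fibre derivative of $Q$. By (4), line $a$ contributes at most
$$p_a\bigl(\mathcal L(\partial_u\sigma_a)+\mathcal L(\partial_u\tau_a)\bigr)$$
if it has no kick, and at most
$$p_a\bigl(-3\epsilon+\mathcal L(\partial_u\sigma_a/p_a)+\mathcal L(\partial_u\tau_a)\bigr)\tag{7}$$
if it has the kick $h$.

We claim that delays can make the two $\mathcal L$-terms in (7) arbitrarily small. Let $K'\in C_c^\infty(\square)$ have $\partial_uK'$ small, and let $\chi$ be a bump function of integral one. By (2), the delay $\Xi=u+\varepsilon_a\chi(s)K'(y)$ adds $\partial_uK'$ to $\sigma_a$ or to $\tau_a$. So, given $g$ with $\mathcal L(g)<\infty$, we need such a $K'$ with $\mathcal L(g+\partial_u^2K')$ small.

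By truncation and $L^1$ approximation, we may assume $g\in C_c^\infty(\square)$. Choose a smooth 1-periodic $\varphi\ge0$ of mean one, so concentrated that $\int_0^1\log(1+\|g\|_\infty\varphi)$ is small. Take a periodic $\Psi$ with $\Psi''=\varphi-1$, and put $K'=n^{-2}g(y)\Psi(nu)$. Then
$$\partial_uK'=O(1/n),\qquad g+\partial_u^2K'=g\,\varphi(nu)+O(1/n).$$
This proves the claim.

By Lemma 2(c), there is a finite set of lines with $\sum p_a>1/2$ such that the other lines contribute less than $\epsilon$ in total. In each chosen line install the kick $h$, together with delays making (7) less than $-2\epsilon p_a$. The total integral is then negative. Birkhoff's theorem gives $\int\lambda_1<0$, which is (6) by Lemma 4. ∎

## 6. Straight tubes

Fix an unmodified spare line $e$. In this section only finitely many lines are modified, and (M) holds. A line is *frozen* if it is $e$, has been modified, or has occurred in a word chosen earlier. Frozen lines are never changed again. A line is *fresh* if it is spare and not frozen.

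Put
$$Z_w=\overline{U_e}\times\overline{V_{we}}\times\mathbb R,\qquad A_w=\alpha_w\beta_w^{-1}.$$
Call $w$ *clear* if $Q_w$ is defined on all of $Z_w$.

For clear $w$, each twist function in $Q_w$ is evaluated only on a compact subset of its domain. It can therefore be replaced by a globally smooth function. Conjugation by $\alpha_a$ or $\beta_a$ takes twists to twists and shears to shears. So by (3) and (4),
$$Q_w=\Pi A_w\quad\text{on }Z_w,$$
where $\Pi$ is a finite product of smooth twists and shears. The least number of shears needed is the *complexity* of $w$.

**Lemma 7 (unfolding).** *Let $w$ be clear and of positive complexity. After an arbitrarily small delay and kick in one fresh line $a$, some word $w'=we^na$, $n\ge1$, is clear and has smaller complexity.*

*Proof.* We have $Z_{w'}\subset Z_w$. The word $w'$ is clear, because the added steps evaluate $\tau_e$ and $\tau_a$ only over closed boxes of spare symbols.

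Write $Q_w=T_\rho S_c\Pi'A_w$ on $Z_w$, where $\Pi'$ has one shear fewer. We use a delay to cancel all the twists that follow $S_c$, and then a kick to cancel $S_c$.

*Choices independent of $a$ and $n$.* Let $I\subset\mathbb I$ be a compact interval containing $u_e$ and the $u$-projection of $Q_wZ_w$. Let $I'\times V'\subset\square$ be a compact box neighbourhood of $I\times\overline{V_e}$ on which all $v_i>2/N$.

Choose $\varphi\in C_c^\infty(\mathbb I)$ with $\varphi'\le1$ and $\varphi(u)=u-u_e$ on $I'$. Choose compactly supported cutoffs with values in $[0,1]$: a function $\chi_1(v)$ equal to 1 on $V'$, and $\chi_2\in C_c^\infty(1,3)$ equal to 1 on $[\frac32,\frac52]$. Choose $\chi_3$ supported in $[\frac32,\frac52]$ with integral one. Finally choose $K\in C_c^\infty(\square)$ with $\partial_uK=1/2$ near $\{u_e\}\times\overline{V_e}$.

*The twist to be cancelled.* Fix a fresh $a$, large enough that $\varepsilon_a|\partial_uK|\le1/100$. Put $\eta=p_e^n$ and $A=\alpha_e^n\beta_a^{-1}\beta_e^{-n}$. For $(u,v)\in I'\times V'$, the map $T_{\tau_a}\beta_a^{-1}Q_e^nT_\rho$ sends $(u,\beta_e^n\beta_av,t)$ to $(\alpha_e^nu,v,t+P_n(u,v))$, where
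$$P_n(u,v)=\rho(u,\beta_e^n\beta_av)+\sum_{i=0}^{n-1}r(\alpha_e^iu,\beta_e^{n-1-i}\beta_av)+\tau_a(\alpha_e^nu,v).$$
All arguments stay in fixed compact sets on which the functions are smooth. Each derivative of the $i$-th summand gains a factor at most $2^{-i}$ or $2^{-(n-1-i)}$. Hence every derivative of $P_n$ of positive order is bounded uniformly in $n$.

*The delay.* Define $\Theta_n$ by $\Theta_n^{-1}=(\xi_n,v,s)$, where
$$\xi_n=u-(1-\eta)\chi_1(v)\chi_2(s)\varphi(u).$$
This is a diffeomorphism, since $\partial_u\xi_n\ge\eta$. For $(u,v)\in I'\times V'$, the first coordinate of $\Theta_n(\alpha_e^nu,v,s)$ is
$$u_e+\frac{\eta\,(u-u_e)}{1-(1-\eta)\chi_2(s)}.$$
This equals $u$ for $s\in[\frac32,\frac52]$. So $\Theta_n$ spreads the thin set $\alpha_e^n(I')\times V'$ out to a fixed size. By (2), it adds a constant $C_n$ to $\tau_a$ on that set.

By the bound on $P_n$, there are integers $j_n$ and functions $K_n$, supported in $I'\times V'$ and bounded in $C^\infty$, such that
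$$P_n+C_n+\partial_uK_n=j_n\quad\text{on }I\times\overline{V_e}.$$
Put $\Theta_n'(u,v,s)=(u+\varepsilon_a\eta\,\chi_3(s)K_n(u,v),v,s)$. It tends to the identity in $C^\infty$ as $n\to\infty$.

Install the delay $\Theta_n'\Theta_n$. By (2), it adds $C_n+\partial_uK_n(u,v)$ to $\tau_a(\alpha_e^nu,v)$. With the new $\tau_a$ we therefore have, on $Z_{w'}$,
$$T_{\tau_a}\beta_a^{-1}Q_e^nQ_w=T_{j_n}AS_c\Pi'A_w=S_{\eta c}T_{j_n}A\Pi'A_w.\tag{8}$$

*The kick.* Install the kick with function $K$ and parameter $c'=-\eta c/2$. Since $\sin2\pi(t-\frac12)=-\sin2\pi t$, formula (3) gives $h_a=S_{2c'}=S_{-\eta c}$ on a fixed neighbourhood of $\{u_e\}\times\overline{V_e}\times\mathbb R$, for large $n$. That neighbourhood contains the image of $Z_{w'}$ under (8) for large $n$. Thus
$$Q_{w'}=\alpha_aT_{\sigma_a+j_n}A\Pi'A_w\quad\text{on }Z_{w'}.$$
Since $\alpha_aAA_w=A_{w'}$, the complexity has dropped.

*Smallness.* Fix $a$ and let $n\to\infty$. The kick tends to the identity. The first coordinate of $(\Theta_n'\Theta_n)^{-1}$ tends in $C^\infty$ to $u-\chi_1\chi_2\varphi$, and it equals $u$ outside a fixed compact set. By (1), the change in $X$ tends to $\varepsilon_aY$, where $Y$ is compactly supported and independent of $a$. By Lemma 2(b), both modifications are as small as we wish if we take first $a$ and then $n$ large. ∎

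We regard subsets of $\bar\Omega$ as periodic subsets of $\Omega$, and write $|\cdot|$ for their measure in $\bar\Omega$.

**Proposition 8.** *Let $O\subset\bar\Omega$ be open and nonempty. There are arbitrarily small modifications in finitely many fresh lines, and an open set $B\subset\bar\Omega$ of arbitrarily small measure, such that:*

1. *$B\cap O\ne\emptyset$;*
2. *the cocycle $\gamma$ changes by $1_B-1_B\circ Q$ almost everywhere, where $Q$ is the new return map;*
3. *the new windows do not violate (M).*

*Statements 2 and 3 remain true after any later modifications of unfrozen lines.*

*Proof. Step 1: a word that passes through $O$.* Choose $v=\beta_{w_2}v_e$ whose fibre meets $O$. By Lemma 3, some $\Gamma_{w_1}(v)$ meets $O$. Put $w_0=ew_1w_2$.

Then $Q_{w_0}$ is defined on $L(\beta_{w_0}v_e)$, and the image of this line under $Q_{ew_1}$ meets $O$. By continuity and periodicity, both statements hold for all lines $\{y\}\times\mathbb R$ with $y$ in a neighbourhood $\mathcal N$ of $(u_e,\beta_{w_0}v_e)$.

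Let $w=e^nw_0e^n$. For large $n$ we have $Q_e^nZ_w\subset\mathcal N\times\mathbb R$. The first and last $n$ steps evaluate $\tau_e$ only over $\overline{V_e}$. So $w$ is clear, and it has the following property:

$(*)$ for every line $\{y\}\times\mathbb R\subset Z_w$, the image under some prefix of $w$ meets $O$.

The extensions in Lemma 7 preserve $(*)$. After finitely many of them we may assume that $w$ has complexity zero. It still begins with $e$.

*Step 2: closing the tube.* Put $\hat w=ewe$, and let $n$ now denote its length. Choose a fresh $a$ and set
$$R_a^-=U_e\times V_{\hat wae},\qquad R_a^+=\alpha_{a\hat w}(U_e)\times V_e.$$
Install no kick in line $a$. By Lemma 2(a), this modification is small when $|a|$ is large.

Let $Y=\alpha_a(R_a^-)\times\mathbb R$. The map $Q_e$ is defined on $\overline Y$ and sends it into $Z_w$. The last $Q_e$ in $Q_{\hat w}$ evaluates $\tau_e$ over $V_a$. Hence $Q^n$ is defined on $\overline Y$, and there it equals a twist composed with $A_{\hat w}$. Consequently
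$$Q^nY=\beta_a(R_a^+)\times\mathbb R,\qquad Q^{-1}Y=\beta_a(R_a^-)\times\mathbb R\quad\text{mod }0.$$

Put $B=\bigcup_{i=0}^nQ^iY$. This is an open set with $|B|\le(n+1)p_a$. It meets $O$ by $(*)$, because $QY$ contains a whole line of $Z_w$. The sets $Q^iY$ are disjoint: the symbol $a$ does not occur in $\hat w$, so the position of the first $a$ in the expansion of $v$ determines $i$. Therefore
$$1_B-1_B\circ Q=1_{Q^nY}-1_{Q^{-1}Y}\quad\text{a.e.}$$
By (5), the right side is the new contribution of line $a$ to $\gamma$. Its old contribution was zero, since the two default windows coincide.

*Step 3: the Markov property.* The new hyperplane walls contain faces of cylinder sets, so they give $v\notin\mathcal V$.

The remaining walls of $R_a^-$ give points with $u\in\partial U_e$. These are not in the image of $Q$.

The remaining walls of $R_a^+$ give points $Q^nx$ with $x\in\overline Y$ and $u(x)\in\alpha_a(\partial U_e)$. Since line $a$ has no kick, a preimage of $x$ would have $u\in\partial U_e$. So $x\notin\operatorname{Im}Q^2$, and injectivity gives $Q^nx\notin\Lambda$.

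These arguments use only line $a$ and the lines of $\hat w$, all of which are now frozen. ∎

## 7. Proofs of the theorems

*Proof of Theorem A.* Start with the system of Proposition 6. It satisfies (M), since its windows are default. Fix an unmodified spare line $e$. The function
$$f\mapsto\int\lambda_{\max}\,dm=\inf_n\frac1n\int\log\|Df^n\|\,dm$$
is upper semicontinuous in the $C^1$ topology. So (6) persists under all modifications of sufficiently small total size.

Apply Proposition 8 repeatedly, obtaining sets $B_1,B_2,\dots$. Make the modifications so small that they converge in $C^\infty$ under both embeddings and the limit satisfies (6). Each line is modified at most once. So the limit is a system, it satisfies (M), and line $e$ is unmodified. By Proposition 5, the limit $f$ is Bernoulli with nonzero exponents.

It remains to specify the open sets used. Put $b_\nu=\sum_{\mu\le\nu}1_{B_\mu}$. Enumerate a countable basis of nonempty open sets of $\bar\Omega$, and devote $k$ consecutive steps to each basis set.

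* If step $\nu$ is the first of these, take for $O$ a nonempty open subset of the basis set on which $b_{\nu-1}$ is constant. Such a subset exists because the boundary of an open set is nowhere dense.
* At the other $k-1$ steps take $O=O_{\nu-1}$.

In both cases put $O_\nu=O\cap B_\nu$. Then $b_\nu$ is constant on the nonempty open set $O_\nu$. During the $k$ steps these constants run through $k$ consecutive integers.

Require also that $|B_\nu|<2^{-\nu}|O_\mu|$ for all $\mu<\nu$. Then $b=\sum_\nu1_{B_\nu}$ is finite almost everywhere, and $b=b_\nu$ on a subset of $O_\nu$ of positive measure. Hence
$$\bigl|O\cap\{b\equiv i \bmod k\}\bigr|>0\quad\text{for every }i\text{ and every nonempty open }O\subset\bar\Omega.\tag{9}$$

The initial cocycle was zero, so Proposition 8 gives $\gamma=b-b\circ Q$ almost everywhere. By (5), the function
$$(x,j)\mapsto j-b(x)\in\mathbb Z_k$$
is invariant under the return map of $F^{-1}$. Let $E_1,\dots,E_k$ be the unions of the $F$-orbits through its level sets.

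These sets partition $\widetilde W$ mod 0, and the deck group permutes them cyclically. So each has measure $1/k$, and the covering projection is an isomorphism from $F|E_j$ to $f$. Thus $F|E_j$ is Bernoulli. The derivative of the projection is a measurable conjugacy between the two bounded derivative cocycles. By recurrence they have the same exponents, which are therefore nonzero.

Finally, almost every orbit meets the interior of $D\times\mathbb Z_k$. So every nonempty open subset of $M$ has an iterate that contains a nonempty open subset of $D\times\mathbb Z_k$. By (9), it meets every $E_j$ in positive measure. ∎

*Proof of Theorem B.* Run the same induction, starting from the unmodified flow of Lemma 2 and dropping (6). There are no kicks, so every clear word has complexity zero and only windows are changed. The result is a smooth flow on $W$, together with its lift to $\widetilde W$.

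The return map to $\Sigma$ is the baker map $\alpha_ay\mapsto\beta_ay$, so the flow on $W$ is ergodic. The computation in Lemma 4 gives $\lambda_1=0$, in the flow direction, and $\lambda_2=-(d-2)\lambda_0$. Thus all transverse exponents are nonzero.

The function $b$ now does not depend on $t$. So $j-b(y)$ is invariant under the return map of the lifted flow. As above, its level sets give $k$ ergodic components of full support, each isomorphic to the flow on $W$ and with the same exponents. ∎
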